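\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
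\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\title{Sharp Bias Asymptotics for Random Matching\\ with an Arbitrary Target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the optimal quadratic matching of two independent $n$-point samples from different distributions.
The source has a measurable density, bounded above and away from zero, on a bounded convex domain.
The target is any compactly supported probability measure.
In the plane, we prove that the bias of the empirical squared Wasserstein distance is $(\cA/2\pi+o(1))\log n/n$, where $\cA$ is the integral of the square root of the Alexandrov Hessian determinant of the Brenier potential.
For distinct distributions, this law was previously known when the densities are smooth and the optimal map is a smooth diffeomorphism.
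In dimensions $d\ge3$, we show that the bias is $O(n^{-2/d})$ uniformly over bounded targets, which improves the general bounds in dimensions three and four.
Both orders are attained by every target that is not singular.
The proofs use an exact formula for the bias in terms of the eigenvalues of a graph Laplacian on Laguerre cells, together with a uniform eigenvalue bound and a Weyl law for that Laplacian.
\end{abstract}

\section{Introduction}

\subsection{Motivation and basic setup}

Bipartite matching pairs the points of one sample with those of another at the least total cost.
Let $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ be independent points of $\R^d$ with respective laws $\mu$ and $\nu$, and let $\mu_n$ and $\nu_n$ be their empirical measures.
For squared Euclidean cost, the optimal cost per pair is
$$
W_2^2(\mu_n,\nu_n)=\min_{\pi}\frac1n\sum_{i=1}^n|X_i-Y_{\pi(i)}|^2,
$$
where $\pi$ ranges over permutations.
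This is the plug-in estimator of the squared Wasserstein distance $W_2^2(\mu,\nu)$.
We study its bias,
$$
\beta_n(\mu,\nu)\coloneqq\E\,W_2^2(\mu_n,\nu_n)-W_2^2(\mu,\nu)\ge0 .
$$
The number $n\beta_n$ is the expected excess cost of the matching over its population benchmark.
Equivalently, $\beta_n$ is the excess cost of the coupling produced by minibatch optimal transport with batch size $n$.

Dimension two is critical for this problem.
For two uniform samples in the unit square, \citet{AKT} discovered the logarithmic correction, and \citet{AST} proved the prediction $\beta_n\sim\log n/(2\pi n)$ of \citet{CLPS}.
When the distributions differ, the answer involves the Brenier potential $\varphi$, the convex function whose gradient transports $\mu$ to $\nu$.
If $\Omega$ is the domain of $\mu$, put
\begin{equation}\label{eq:area}
\cA(\mu,\nu)\coloneqq\int_\Omega\sqrt{\det D^2\varphi(x)}\,dx .
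\end{equation}
\citet[Theorem 1]{Xu} recently showed that $\beta_n\sim\cA\log n/(2\pi n)$, and also found the next term.
That theorem assumes smooth positive densities and requires $\nabla\varphi$ to be a smooth diffeomorphism with uniformly positive Jacobian matrix.

The last requirement concerns the solution of the transport problem, and it fails for simple data.
The optimal map from one disc to two separated discs is discontinuous, and connected nonconvex targets can also produce discontinuities \citep{Caffarelli}.
The Hessian of $\varphi$ is then only a measure, and the usual comparison with a uniformly elliptic Poisson equation is unavailable.
The general bound that remains in the plane is $\beta_n=O(n^{-1/2})$ \citep{Chizat,MNW}.
To our knowledge, even the order of the bias has been open in this situation.

We determine the order and the constant with no assumption on the map.
A convex function is twice differentiable almost everywhere, and in (\ref{eq:area}) we use this pointwise Hessian.

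\begin{theorem}[Planar matching law]\label{thm:planar}
Let $\Omega\subset\R^2$ be a bounded convex open set, and let $\mu$ have a measurable density on $\Omega$ that is bounded above and away from zero.
For every compactly supported probability measure $\nu$ on $\R^2$,
$$
\lim_{n\to\infty}\frac{n}{\log n}\,\beta_n(\mu,\nu)=\frac{\cA(\mu,\nu)}{2\pi}.
$$
The limit is finite, and it is zero exactly when $\nu$ is singular with respect to Lebesgue measure.
\end{theorem}

Appendix \ref{app:planar} contains the proof.
For instance, if $\mu$ and $\nu$ are uniform on $\Omega$ and on a bounded Borel set $\Lambda$ of positive area, the limit is $\sqrt{|\Omega||\Lambda|}/(2\pi)$, whatever the shape of $\Lambda$.

\subsection{Overview of the results}

Our starting point is an exact formula, valid in every dimension.
Give the points $Y_1,\dots,Y_n$ random masses that are uniformly distributed on the simplex, and transport $\mu$ to the resulting measure.
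This divides $\Omega$ into convex Laguerre cells.
The linearization of the cell masses in the dual variables is a weighted graph Laplacian.
If $\lambda_1\le\lambda_2\le\cdots$ are its nonzero eigenvalues and the source density is continuous, Theorem \ref{thm:trace} states that
\begin{equation}\label{eq:introtrace}
\beta_{n-1}-\beta_n=\frac{2}{n(n-1)}\,\E\sum_{j\ge1}\frac1{\lambda_j}.
\end{equation}
The linearization is taken at the random discrete problem, so (\ref{eq:introtrace}) has no remainder and involves no derivative of $\varphi$.

Two deterministic results control the spectrum.
Theorem \ref{thm:eigen} gives $\lambda_j\ge c\,j^{2/d}$ for all positions and masses of the atoms in a given ball.
Summing (\ref{eq:introtrace}) then yields
$$
\beta_n\le C a_{n,d},\qquad
a_{n,d}\coloneqq\begin{cases}\log n/n,&d=2,\\ n^{-2/d},&d\ge3,\end{cases}
$$
with a constant that depends on the target only through its diameter (Theorem \ref{thm:order}).
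Theorem \ref{thm:weyl} is a Weyl law: it counts the eigenvalues at every length scale that is large compared with the error of the discrete transport map.
The count is governed by the integral (\ref{eq:area}), and the singular part of the Hessian does not contribute.
In the plane these scales carry all but $o(\log n)$ of the sum in (\ref{eq:introtrace}), which identifies the constant.

A first-order expansion of the transport cost in the source measure, with a quadratic remainder, finally removes the continuity of the density.

\subsection{Related literature}

For a common planar distribution, \citet{AGT} extend the law of \citet{AST} to H\"older densities on connected Lipschitz domains, and \citet{AGGT} treat other powers of the distance.
The closest work is \citet{Xu}, which covers distinct smooth distributions and proves the constant-order predictions of the physics literature.
We use one result from that paper, an averaging identity that replaces the source sample by random target masses (Lemma \ref{lem:xu}).
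Xu goes on to evaluate the resulting cost by heat smoothing, whereas we differentiate it in the masses.

In statistical optimal transport, \citet{Chizat} and \citet{MNW} bound the error of the plug-in estimator for arbitrary compactly supported measures.
\citet{MBNW} obtain faster bounds on the bias when the potential is smooth and strongly convex.
\citet{BDN} raise the problem of quantifying the bias of minibatch transport and prove an $O(1/n)$ bound for a Gaussian source and a finitely supported target.
\citet{Jeon} finds the exact error of the minibatch plan for such targets.
Section \ref{sec:comparison} compares our bounds with these results.

The Laguerre Laplacian is the Hessian in the Newton method of \citet{KMT}.
Its spectral gap is studied there and by \citet{BK}, and its inverse appears in the fluctuation analysis of \citet{Feng}.
\citet{DM} use the inequality of \citet{BL} to obtain a gap that does not deteriorate with the number of atoms.
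We apply their idea on many small convex pieces in order to reach the higher eigenvalues.
The pieces come from a localized form of the approximation of convex functions by polyhedral ones \citep{Dudley}.
Counting such pieces through the volume product of polar bodies is an idea of \citet{AFM}.

The differential operator behind (\ref{eq:introtrace}) is the Wright--Fisher generator, whose action on Dirichlet mixtures underlies the transition function of \citet{EG}.
Theorem \ref{thm:planar} also has an analogue in convex geometry, where \citet{Schutt} showed that the affine surface area governs random polytopes in an arbitrary convex body.

\subsection{Organization}

Section \ref{sec:setup} introduces the assumptions and the Laplacian.
Section \ref{sec:spectrum} presents the two spectral results, and Section \ref{sec:bias} applies them to the bias.
Proofs are collected in Appendix \ref{app:proofs}.

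\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm of a vector and for the Lebesgue measure of a set.
The open ball with center $x$ and radius $r$ is $B(x,r)$, and $B_r\coloneqq B(0,r)$.
Surface measure on hyperplanes is $dS$, and $\norm{\cdot}_1$ is the norm of $L^1(\Omega)$ for Lebesgue measure.
The convex conjugate of $f:\R^d\to\R$ is $f^*(y)\coloneqq\sup_x(x\cdot y-f(x))$.
For symmetric matrices, $\preceq$ is the positive semidefinite order.
Constants $c_d$ and $C_d$ depend only on $d$.
Constants $C$ may also depend on $\Omega$ and on the density bounds, but not on sample sizes or on the target.

\section{Setup, definitions, and assumptions}\label{sec:setup}

\subsection{Distributions and potentials}

The following assumption is in force throughout.

\begin{assumption}[Source and target]\label{ass:base}
Let $d\ge2$.
The source $\mu$ is concentrated on a bounded convex open set $\Omega\subset\R^d$, where it has a measurable density $\rho$ with $0<\rho_-\le\rho\le\rho_+<\infty$.
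The target $\nu$ is a compactly supported probability measure on $\R^d$.
We put $\kappa\coloneqq\rho_+/\rho_-$.
\end{assumption}

Let $\cM(\mu,\nu)$ be the maximum of $\int x\cdot y\,d\gamma$ over couplings $\gamma$ of $\mu$ and $\nu$.
Empirical second moments are unbiased, so
$$
\beta_n(\mu,\nu)=2\bigl(\cM(\mu,\nu)-\E\,\cM(\mu_n,\nu_n)\bigr).
$$
Hence $\beta_n$ is unchanged when one measure is translated, and is multiplied by $t$ when one measure is dilated by $t>0$.
For $d=2$, the same is true of $\cA$.
We may therefore assume that $\Omega\subset B_1$ and that all targets are supported in $\overline B_1$.
The function $\cM$ is then $1$-Lipschitz in each argument for the distance $W_1$.

By Brenier's theorem and Kantorovich duality \citep[Chapters 1--2]{Villani}, every target $\sigma$ has a potential of the form $f(x)=\max_{y\in\supp\sigma}(x\cdot y-b(y))$, with $b$ continuous, whose gradient transports $\mu$ to $\sigma$.
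It is convex and $1$-Lipschitz on $\R^d$, and is unique on $\Omega$ up to a constant.
Its dual gap is
$$
G_f(x,y)\coloneqq f(x)+f^*(y)-x\cdot y\ge0 .
$$
Thus $\cM(\mu',\sigma')\le\int f\,d\mu'+\int f^*d\sigma'$ for all $\mu'$ and $\sigma'$, with equality for $(\mu,\sigma)$.
We reserve $\varphi$ for the potential of $\nu$.

Let $H$ be the density of the absolutely continuous part of the distributional Hessian of $\varphi$.
Alexandrov's theorem \citep[Chapter 6]{EvansGariepy} states that, for almost every $x$,
\begin{equation}\label{eq:alexandrov}
r^{-2}\bigl(\varphi(x+rz)-\varphi(x)-r\nabla\varphi(x)\cdot z\bigr)\longrightarrow\tfrac12z^\top H(x)z\qquad(r\to0),
\end{equation}
locally uniformly in $z$.
The next lemma is a form of the Jacobian equation of \citet{McCann}.

\begin{lemma}[Jacobian equation]\label{lem:jacobian}
Let $p$ be the density of the absolutely continuous part of $\nu$, and let $\Omega_+\coloneqq\{x\in\Omega:\det H(x)>0\}$.
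Then $\nabla\varphi$ transports $\mu|_{\Omega_+}$ to $p\,dy$, and $\rho=p(\nabla\varphi)\det H$ almost everywhere on $\Omega_+$.
In particular, $\cA\le(|\Omega|\,|\{p>0\}|)^{1/2}$, and $\cA=0$ exactly when $\nu$ is singular.
\end{lemma}

A small dual gap forces a coupling to stay near the graph of the gradient.
See \citet{LN} for a related estimate for Lipschitz maps.

\begin{lemma}[The gap controls the map]\label{lem:gap}
Let $f$ be convex and $1$-Lipschitz on $\R^d$.
If the first marginal of a probability measure $\gamma$ on $B_1\times\R^d$ has density at most $\rho_+$, then
$$
\int|y-\nabla f(x)|\,d\gamma\le C_d\Bigl(\rho_+\int G_f\,d\gamma\Bigr)^{1/2}.
$$
\end{lemma}

Both lemmas are proved in Appendix \ref{app:setup}.

\subsection{Laguerre cells and their Laplacian}

We call $u(x)=\max_{1\le j\le k}(x\cdot y_j-\psi_j)$ \emph{polyhedral} if the slopes $y_j$ are distinct and every cell $V_j\coloneqq\{x\in\R^d:u(x)=x\cdot y_j-\psi_j\}$ has nonempty interior.
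A vector $v\in\R^k$ is identified with the function equal to $v_j$ on the interior of $V_j$.
The distributional Hessian of $u$ is the matrix measure
\begin{equation}\label{eq:hessian}
D^2u=\sum_{i<j}\frac{(y_i-y_j)(y_i-y_j)^\top}{|y_i-y_j|}\,dS|_{V_i\cap V_j},
\end{equation}
and $\Delta u$ denotes its trace.

\begin{definition}[Energy and counting function]\label{def:count}
Let $U$ be a bounded open set and $w$ a positive continuous weight on $\overline U$.
For $v\in\R^k$ and $\eps>0$, set
$$
\cE_U^w(v)\coloneqq\sum_{i<j}\frac{(v_i-v_j)^2}{|y_i-y_j|}\int_{V_i\cap V_j\cap U}w\,dS,
\qquad
q_{U,\eps}(v)\coloneqq\int_Uv^2w\,dx-\eps\,\cE_U^w(v).
$$
The counting function $N_U(\eps)=N_U(\eps;u,w)$ is the largest dimension of a subspace on which $q_{U,\eps}$ is positive definite.
\end{definition}

If disjoint open sets $U_1,\dots,U_p\subset U$ cover $U$ up to a null set, then $q_{U,\eps}\le\sum_iq_{U_i,\eps}$.
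Each $q_{U_i,\eps}$ is nonpositive on a subspace of codimension $N_{U_i}(\eps)$, so
\begin{equation}\label{eq:bracket}
N_U(\eps)\le\sum_{i=1}^pN_{U_i}(\eps).
\end{equation}

The energy is the derivative of the cell masses, as in \citet{KMT}.

\begin{lemma}[Derivative of the cell masses]\label{lem:masses}
Let $P$ be a bounded convex open set that meets every cell, and let $w$ be a positive continuous weight on $\overline P$.
The map $\psi\mapsto(\int_{V_j\cap P}w\,dx)_{j\le k}$ is $C^1$ near the given $\psi$.
Its Jacobian is $-\sL$, where $\sL$ is the symmetric matrix with $v^\top\sL v=\cE_P^w(v)$.
\end{lemma}

The short proof is included in Appendix \ref{app:setup}.

Suppose now that $\rho$ is continuous on $\overline\Omega$, and let $\sigma=\sum_{j\le k}a_j\delta_{y_j}$ have distinct atoms and positive masses.
Its potential $u$ is polyhedral, with $\mu(V_j)=a_j$.
The \emph{Laguerre Laplacian} of $(\mu,\sigma)$ is the matrix $\sL$ for $P=\Omega$ and $w=\rho$.
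Let $0=\lambda_0\le\lambda_1\le\dots\le\lambda_{k-1}$ be the eigenvalues of $\sL v=\lambda\diag(a)v$.
Then $N_\Omega(\eps)=\#\{j\ge0:\eps\lambda_j<1\}$, and we define
\begin{equation}\label{eq:K}
\cK(\mu,\sigma)\coloneqq\sum_{j=1}^{k-1}\frac1{\lambda_j}=\int_0^\infty\bigl(N_\Omega(\eps)-1\bigr)\,d\eps .
\end{equation}
Theorem \ref{thm:eigen} will show that $\lambda_1>0$ when $k\ge2$.

\subsection{Dirichlet weights}

Let $A=(A_1,\dots,A_n)$ be uniform on the simplex $\{a\ge0:\sum_ja_j=1\}$ and independent of the samples.
Put $\widetilde\nu_n\coloneqq\sum_jA_j\delta_{Y_j}$, and let $u_n$ be the potential from $\mu$ to $\widetilde\nu_n$.
We quote the following result, which is \citet[Theorem 2]{Xu} for the costs $c_j(x)=-x\cdot y_j$.

\begin{lemma}[Averaging identity]\label{lem:xu}
For every compactly supported probability measure $\mu$ and all fixed points $y_1,\dots,y_n$, not necessarily distinct,
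$$
\E\,\cM\Bigl(\mu_n,\frac1n\sum_j\delta_{y_j}\Bigr)=\E\,\cM\Bigl(\mu,\sum_jA_j\delta_{y_j}\Bigr).
$$
\end{lemma}

Averaging over the target points and using $\E\,\widetilde\nu_n=\nu$ gives
\begin{equation}\label{eq:biasgap}
\beta_n=2\bigl(\cM(\mu,\nu)-\E\,\cM(\mu,\widetilde\nu_n)\bigr)=2\,\E\int G_\varphi(x,\nabla u_n(x))\,d\mu(x).
\end{equation}
Lemma \ref{lem:gap} and Jensen's inequality then yield
\begin{equation}\label{eq:maperror}
\E\,\norm{\nabla u_n-\nabla\varphi}_1\le C\beta_n^{1/2}.
\end{equation}

\section{Spectrum of the Laguerre Laplacian}\label{sec:spectrum}

The results of this section are deterministic.

\subsection{A uniform eigenvalue bound}

On a convex set where $u$ is almost affine, the energy controls the variance.
The next lemma is a semidiscrete Brascamp--Lieb inequality of the kind used by \citet{DM}.

\begin{lemma}[Local Poincar\'e inequality]\label{lem:poincare}
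Let $u$ be polyhedral, $P$ a bounded convex open set, and $\eps>0$.
If $0\le u-\ell\le\eps$ on $P$ for an affine function $\ell$, then
$$
\min_{c\in\R}\int_P(v-c)^2dx\le3\eps\,\cE_P^1(v)\qquad(v\in\R^k).
$$
\end{lemma}

Consequently, for a weight with $\sup w/\inf w\le\kappa$,
\begin{equation}\label{eq:onemode}
0\le u-\ell\le\frac{\eps}{3\kappa}\ \text{ on }P\quad\Longrightarrow\quad N_P(\eps)\le1,
\end{equation}
because $q_{P,\eps}$ is then nonpositive on the subspace $\int_Pv\,dx=0$.
It remains to count how many such sets are needed.

\begin{lemma}[Covering by almost affine pieces]\label{lem:cover}
Let $u$ be convex and $1$-Lipschitz on $\R^d$, let $E\subset B_1$ be nonempty, and let $0<\eps\le1$.
There are convex polyhedra $P_1,\dots,P_p$ with disjoint interiors that cover $\R^d$, and affine functions $\ell_1,\dots,\ell_p$, such that
$$
0\le u-\ell_i\le\eps\ \text{ on }E\cap P_i,\qquad
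\diam(E\cap P_i)\le3\sqrt\eps,\qquad
p\le C_d\,\eps^{-d/2}\,|E+B_{\sqrt\eps}|^{1/2}.
$$
\end{lemma}

The factor $|E+B_{\sqrt\eps}|^{1/2}$ shows that a small set needs few pieces, however singular $u$ is on it.
This is what lets us discard the discontinuities of the map in the Weyl law.
For the uniform bound, the case $E=\Omega$ suffices.

\begin{theorem}[Uniform eigenvalue bound]\label{thm:eigen}
Suppose $\rho$ is continuous on $\overline\Omega$.
For every probability measure $\sigma$ on $\overline B_1$ with finite support of size $k$,
$$
N_\Omega(\eps)-1\le C_d(\kappa/\eps)^{d/2}\quad(\eps>0),\qquad N_\Omega(\eps)=1\quad(\eps\ge6\kappa).
$$
In particular, $\lambda_j\ge c_d\,j^{2/d}/\kappa$ for $1\le j\le k-1$.
\end{theorem}

The three statements are proved in Appendix \ref{app:eigen}.

\subsection{Weyl law}

Formally, $\cE_\Omega^\rho$ discretizes $\int\nabla v^\top H^{-1}\nabla v\,d\mu$.
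The classical Weyl law for this form involves $\int\sqrt{\det H}\,dx$.
The following theorem justifies that count for an arbitrary convex limit.

\begin{theorem}[Weyl law]\label{thm:weyl}
Let $u_m$ be $1$-Lipschitz polyhedral functions.
Let $w_m$ be continuous weights on $\overline\Omega$ that lie between two positive constants independent of $m$, and let $0<s_m\le r_m\to0$.
Suppose that $\norm{\nabla u_m-\nabla\varphi}_1=o(s_m)$ and that
$$
\omega_m(x)\coloneqq\sup\bigl\{|w_m(x')-\rho(x)|:x'\in\Omega,\ |x'-x|\le s_m\bigr\}
$$
tends to zero in measure on $\Omega$.
Then
$$
r_m^d\,N_\Omega(r_m^2;u_m,w_m)\longrightarrow\frac{|B_1|}{(2\pi)^d}\int_\Omega\sqrt{\det H}\,dx .
$$
\end{theorem}

The proof occupies Appendix \ref{app:weyl}.
If $\rho$ is continuous on $\overline\Omega$, one may take $w_m=\rho$ and $s_m=r_m$.
The only hypothesis is then that the map error is small compared with the length scale $r_m$.

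\section{Bias of the matching cost}\label{sec:bias}

\subsection{Trace formula}

The Hessian of $\cM(\mu,\cdot)$ in the target masses is minus the inverse of the Laguerre Laplacian.
Integrating it over the simplex leaves boundary terms on which one mass vanishes, and these correspond to a sample with one point fewer.

\begin{theorem}[Trace formula]\label{thm:trace}
Suppose $\rho$ is continuous on $\overline\Omega$.
For every $n\ge2$,
$$
\beta_{n-1}-\beta_n=\frac{2\,\E\,\cK(\mu,\widetilde\nu_n)}{n(n-1)},
\qquad\text{and}\qquad
\beta_n=2\sum_{m>n}\frac{\E\,\cK(\mu,\widetilde\nu_m)}{m(m-1)} .
$$
\end{theorem}

See Appendix \ref{app:trace} for the proof.

\subsection{Sharp order in every dimension}

Theorems \ref{thm:eigen} and \ref{thm:trace} together bound the bias.
We state the result without the normalization of Section \ref{sec:setup}.

\begin{theorem}[Order of the bias]\label{thm:order}
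Under Assumption \ref{ass:base}, for every $n\ge2$,
$$
\beta_n(\mu,\nu)\le C_d\,\kappa\,\diam(\Omega)\,\diam(\supp\nu)\,a_{n,d}.
$$
If $\nu$ is not singular with respect to Lebesgue measure, then $\liminf_n\beta_n(\mu,\nu)/a_{n,d}>0$.
\end{theorem}

The upper bound carries over to other sampling schemes and to the minibatch coupling.
Let $\overline\pi_n$ be the law of a uniformly chosen pair in an optimal matching of the two samples.

\begin{corollary}[Other sample sizes and minibatch plans]\label{cor:batch}
Under Assumption \ref{ass:base} and the normalization of Section \ref{sec:setup}, let $m\ge n\ge2$.
The biases of $W_2^2(\mu_m,\nu_n)$, $W_2^2(\mu_n,\nu_m)$, $W_2^2(\mu,\nu_n)$, and $W_2^2(\mu_n,\nu)$ lie in $[0,Ca_{n,d}]$.
Moreover,
$$
\int|y-\nabla\varphi(x)|\,d\overline\pi_n(x,y)\le C\,a_{n,d}^{1/2}.
$$
\end{corollary}

Both results are proved in Appendix \ref{app:trace}.

\subsection{Rough densities}

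Theorem \ref{thm:trace} requires a continuous density, while Theorem \ref{thm:planar} does not.
We therefore replace $\mu$ by a nearby source that depends on $n$.
The appropriate distance is
$$
\delta(\mu,\mu')\coloneqq\sup\Bigl\{\int g\,d(\mu'-\mu):g\text{ Lipschitz},\ \norm{\nabla g}_1\le1\Bigr\}.
$$

\begin{lemma}[Linear expansion in the source]\label{lem:source}
Let $\mu'$ be a probability measure on $\Omega$ with density between $\rho_-/2$ and $2\rho_+$, and put $\delta\coloneqq\delta(\mu,\mu')$.
For any target $\sigma$ on $\overline B_1$, let $f$ and $f'$ be the potentials from $\mu$ and from $\mu'$ to $\sigma$.
Then
$$
\norm{\nabla f-\nabla f'}_1\le C\delta,\qquad
\Bigl|\cM(\mu',\sigma)-\cM(\mu,\sigma)-\int f\,d(\mu'-\mu)\Bigr|\le C\delta^2 .
$$
\end{lemma}

Put $t_n\coloneqq(\log n/n)^{1/2}$.
We need a density that is nearly constant at a scale larger than $t_n$, at a distance smaller than $t_n$ from $\rho$.
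This is possible if we average $\rho$ only where it is already close to its mean.

\begin{lemma}[Approximating densities]\label{lem:approx}
There are numbers $s_n\le t_n\log n$ with $s_n/t_n\to\infty$, and probability measures $\mu^{(n)}=\rho_n\,dx$ on $\Omega$ with $\rho_n$ continuous on $\overline\Omega$ and $\rho_-/2\le\rho_n\le2\rho_+$, such that $\delta(\mu,\mu^{(n)})=o(t_n)$ and
$$
\sup\bigl\{|\rho_n(x')-\rho(x)|:x'\in\Omega,\ |x'-x|\le s_n\bigr\}\longrightarrow0\quad\text{in measure on }\Omega .
$$
\end{lemma}

Appendix \ref{app:planar} proves these lemmas and deduces Theorem \ref{thm:planar}.

\subsection{Examples and comparison with existing bounds}\label{sec:comparison}

The planar constant can often be computed without finding the optimal map.

\begin{example}[Uniform targets with a singular component]\label{ex:uniform}
Let $d=2$, let $\mu$ be uniform on $\Omega$, and let $\Lambda$ be a bounded Borel set of positive area.
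Take $\nu=\theta\,\mathrm{Unif}(\Lambda)+(1-\theta)\nu_s$, where $0<\theta\le1$ and $\nu_s$ is singular with compact support.
Lemma \ref{lem:jacobian} gives $|\Omega_+|=\theta|\Omega|$ and $\det H=|\Lambda|/(\theta|\Omega|)$ on $\Omega_+$.
Hence
$$
\beta_n\sim\frac{\sqrt{\theta|\Omega||\Lambda|}}{2\pi}\,\frac{\log n}{n}.
$$
The set $\Lambda$ may be an annulus, a union of separated discs, or a Cantor set of positive area.
\end{example}

\begin{example}[A common rough density]
If $d=2$ and $\nu=\mu$, then $H=I$ on $\Omega$, and $\E\,W_2^2(\mu_n,\nu_n)\sim|\Omega|\log n/(2\pi n)$.
On convex domains, the formula of \citet{AGT} thus holds without H\"older continuity.
\end{example}

\noindent\textbf{General bounds.}
For arbitrary compactly supported measures, \citet{Chizat} give the orders $n^{-1/2}$ for $d\le3$, $n^{-1/2}\log n$ for $d=4$, and $n^{-2/d}$ for $d\ge5$.
Under Assumption \ref{ass:base}, Theorem \ref{thm:order} improves the resulting bias bounds for $d=2,3,4$ to $\log n/n$, $n^{-2/3}$, and $n^{-1/2}$.
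For $d\ge5$, its upper bound recovers the known order.

\medskip
\noindent\textbf{Smooth maps.}
\citet{MBNW} compare the bias with $\E\,W_2^2(\mu_n,\mu)+\E\,W_2^2(\nu_n,\nu)$.
Such a comparison cannot give our result: for a target on two separated discs, the second term is of order $n^{-1/2}$.
Under the smoothness assumptions of \citet{Xu}, the expansion in that paper is more precise than Theorem \ref{thm:planar}, since it includes the term of order $1/n$.

\begin{remark}[Role of the source]
Some connectedness of one marginal is necessary in dimensions two and three.
If $\mu=\nu$ is uniform on two separated balls, the two samples place numbers of points in the first ball that differ by order $\sqrt n$.
The bias is then at least of order $n^{-1/2}$.
\end{remark}

\section{Conclusion}

We expressed the bias of quadratic random matching through the spectrum of the Laguerre Laplacian.
For a nondegenerate source on a convex domain, this gives the sharp order in every dimension $d\ge2$ and the exact leading constant in the plane, with no regularity of the target or of the optimal map.
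We have not identified the planar second-order term for rough targets or the leading constant for $d\ge3$.
Nonconvex and unbounded sources also remain to be treated.

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Potentials and Laguerre cells}\label{app:setup}

\begin{proof}[Proof of Lemma \ref{lem:jacobian}]
At the points where (\ref{eq:alexandrov}) holds, $\nabla\varphi$ is differentiable with derivative $H$, so the area formula applies on that set \citep[Section 5.5]{AGS}.
It shows that the points with $\det H=0$ are mapped into a Lebesgue null set.
The points with $\det H>0$ are mapped injectively, since $\varphi$ is not affine on any segment starting at such a point.
The area formula then shows that the image of $\mu|_{\Omega_+}$ has a density, equal to $\rho(x)/\det H(x)$ at $\nabla\varphi(x)$.
This identifies the Lebesgue decomposition of $\nu$ and gives $\int_\Omega\det H\,dx=|\{p>0\}|$.
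The bound on $\cA$ follows from Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Let $t>0$, and let $e$ be a coordinate vector or its negative.
Since $f^*(y)\ge(x+te)\cdot y-f(x+te)$, at each point of differentiability we have
\begin{align*}
te\cdot(y-\nabla f(x))&\le G_f(x,y)+f(x+te)-f(x)-te\cdot\nabla f(x)\\
&\le G_f(x,y)+f(x+te)+f(x-te)-2f(x).
\end{align*}
The last expression is the same for $e$ and $-e$.
The second difference is nonnegative, and its integral over any line parallel to $e$ is at most $2t^2$, because $f$ is $1$-Lipschitz.
Hence
$$
\int|y-\nabla f(x)|\,d\gamma\le\frac dt\int G_f\,d\gamma+C_d\,\rho_+t .
$$
Optimizing over $t$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:masses}]
We use the usual slicing argument; compare \citet[Lemma 7(a)]{Jeon}.
Every cell meets $P$ in a set of positive volume, and this persists under small changes of $\psi$.
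Let $\Pi_{ij}$ be the hyperplane on which the $i$th and $j$th affine functions agree.
It separates $V_i$ from $V_j$, so it meets $P$, and $\Pi_{ij}\cap\partial P$ has zero surface measure.
Also $\Pi_{ij}\ne\Pi_{il}$ for distinct $i,j,l$.
Otherwise the three slopes would be collinear, and the cell of the middle one would lie in that hyperplane.

For $j\ne i$, increasing $\psi_j$ moves only the constraint $\Pi_{ij}$ of $V_i$, outward at speed $1/|y_i-y_j|$.
By the preceding paragraph and dominated convergence, $\int_{V_i\cap V_j\cap P}w\,dS$ is continuous in $\psi$.
Fubini's theorem therefore gives the continuous derivative
$$
\frac{\partial}{\partial\psi_j}\int_{V_i\cap P}w\,dx=\frac1{|y_i-y_j|}\int_{V_i\cap V_j\cap P}w\,dS .
$$
The diagonal derivatives follow because the total mass is constant.
\end{proof}

\subsection{The eigenvalue bound}\label{app:eigen}

\begin{proof}[Proof of Lemma \ref{lem:poincare}]
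Discard the cells that do not meet $P$; this changes neither side.
Put
$$
u_s(x)\coloneqq\max_j(x\cdot y_j-\psi_j-sv_j),\qquad
w_s\coloneqq e^{-(u_s-\ell)/\eps},\qquad
Z(s)\coloneqq\int_Pw_s\,dx .
$$
The function $u_s(x)$ is jointly convex in $(x,s)$, so $\log Z$ is concave by the theorem of \citet{Prekopa} on marginals of log-concave functions.

Let $v^s$ be the function equal to $v_j$ on the $j$th cell of $u_s$.
Then $\eps Z'(s)=\int_Pv^sw_s\,dx$, and
$$
\eps\bigl(Z'(s)-Z'(0)\bigr)=\int_P(v^s-v)w_0\,dx+\int_Pv^s(w_s-w_0)\,dx .
$$
Lemma \ref{lem:masses} shows that the first term is $-s\,\cE_P^{w_0}(v)+o(s)$.
By dominated convergence, the second is $s\eps^{-1}\int_Pv^2w_0\,dx+o(s)$.
The inequality $Z(0)Z''(0)\le Z'(0)^2$ thus reads
$$
\min_c\int_P(v-c)^2w_0\,dx\le\eps\,\cE_P^{w_0}(v).
$$
Since $1/3\le w_0\le1$ on $P$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
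\textbf{Step 1.}
We construct the pieces.
Put $F(x)\coloneqq u(x)+|x|^2/2$ and $\Gamma\coloneqq\{(x,y):x\in E,\ y\in\partial F(x)\}\subset B_1\times\overline B_2$.
Choose a maximal family $(x_i,y_i)\in\Gamma$, $1\le i\le p$, such that
$$
b_{ij}\coloneqq(x_i-x_j)\cdot(y_i-y_j)>\eps\qquad(i\ne j).
$$
Such families have bounded size because $|x_i-x_j|>\eps/4$.
Let $\ell_i(x)\coloneqq u(x_i)+(y_i-x_i)\cdot(x-x_i)$, which is an affine minorant of $u$, and set
$$
g_i(z)\coloneqq F(x_i+z)-F(x_i)-y_i\cdot z=(u-\ell_i)(x_i+z)+\tfrac12|z|^2 .
$$
Let $P_i$ be the set of $x$ at which $g_i(x-x_i)$ is smallest among the $p$ values.
These are the sets on which one tangent plane of $F$ is largest, so they are convex polyhedra with disjoint interiors.

For $(x,y)\in\Gamma$, maximality gives an index $j$ with $g_j(x-x_j)\le(x-x_j)\cdot(y-y_j)\le\eps$.
Thus $g_i(x-x_i)\le\eps$ on $E\cap P_i$.
This gives $0\le u-\ell_i\le\eps$ and $|x-x_i|\le\sqrt{2\eps}$ there.

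\textbf{Step 2.}
We attach two disjoint families of convex bodies to the chosen points.
Let $S_i\coloneqq\{g_i\le\eps\}$ and $S_i^*\coloneqq\{g_i^*\le\eps\}$.
Convexity gives $g_i(x_j-x_i)\le b_{ij}$ and $g_i^*(y_j-y_i)\le b_{ij}$.
For $z\in S_i$ and $j\ne i$, Young's inequality yields
$$
z\cdot(y_j-y_i)\le g_i(z)+g_i^*(y_j-y_i)<2b_{ij}.
$$
If $x_i+z/4=x_j+z'/4$ with $z\in S_i$ and $z'\in S_j$, we would obtain
$$
b_{ij}=\tfrac14z\cdot(y_j-y_i)+\tfrac14z'\cdot(y_i-y_j)<b_{ij}.
$$
Hence the sets $x_i+S_i/4$ are disjoint.
Exchanging $x$ and $y$ shows that the sets $y_i+S_i^*/4$ are disjoint.

The bounds $|z|^2/2\le g_i(z)\le2|z|+|z|^2/2$ give $S_i\subset\overline B_{\sqrt{2\eps}}$ and $S_i^*\subset\overline B_{2+\sqrt2}$.
Consequently,
\begin{equation}\label{eq:volumes}
\sum_i|S_i|\le4^d\,|E+B_{\sqrt\eps}|,\qquad\sum_i|S_i^*|\le4^d\,|B_3| .
\end{equation}

\textbf{Step 3.}
We show that $|S_i||S_i^*|\ge c_d\eps^d$.
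Suppose $\xi\cdot z\le\eps$ for all $z\in S_i$.
Then $\xi\cdot z-g_i(z)\le\eps$ on $S_i$.
A point outside $S_i$ has the form $z=tz'$ with $z'\in\partial S_i$ and $t>1$, and there $g_i(z)\ge t\eps\ge\xi\cdot z$.
Thus $g_i^*(\xi)\le\eps$, which proves $\eps S_i^\circ\subset S_i^*$ for the polar body $S_i^\circ$.

The product $|S_i||S_i^\circ|$ is invariant under linear maps.
By John's ellipsoid theorem we may assume $B(c,1)\subset S_i\subset\overline B(c,d)$ for some $c$.
Since $0\in S_i$, we then have $S_i\subset\overline B_{2d}$, and so $|S_i||S_i^\circ|\ge|B_1||B_{1/(2d)}|$.

Cauchy--Schwarz and (\ref{eq:volumes}) now give
$$
p\,(c_d\eps^d)^{1/2}\le\sum_i(|S_i||S_i^*|)^{1/2}\le C_d\,|E+B_{\sqrt\eps}|^{1/2},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
The potential $u$ oscillates by at most $2$ on $\Omega$.
Applying (\ref{eq:onemode}) with a constant $\ell$ gives $N_\Omega(\eps)=1$ for $\eps\ge6\kappa$.
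For $\eps\le3\kappa$, apply Lemma \ref{lem:cover} with $E=\Omega$ and with $\eps/(3\kappa)$ in place of $\eps$.
The sets $\Omega\cap\operatorname{int}P_i$ are convex, so (\ref{eq:bracket}) and (\ref{eq:onemode}) give $N_\Omega(\eps)\le C_d(\kappa/\eps)^{d/2}$.
Monotonicity of $N_\Omega$ covers the range $3\kappa<\eps<6\kappa$.
Finally, $N_\Omega(\eps)-1\ge j$ whenever $\eps\lambda_j<1$, which gives the bound on $\lambda_j$.
\end{proof}

\subsection{The Weyl law}\label{app:weyl}

Let $Q_R\coloneqq(-R/2,R/2)^d$.
For a positive definite matrix $M$, consider the operator $-\dive(M^{-1}\nabla\,\cdot\,)$ on $Q_R$.
Let $\cN^{\mathrm N}(M,R)$ be the number of its Neumann eigenvalues that are at most $1$, and $\cN^{\mathrm D}(M,R)$ the number of its Dirichlet eigenvalues below $1$.
Put $\cN^{\mathrm D}(M,R)\coloneqq0$ for singular $M$.
The classical Weyl law \citep[see, for example,][]{NS}, applied on a parallelepiped after a linear change of variables, gives
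\begin{equation}\label{eq:classical}
\lim_{R\to\infty}\frac{\cN^{\mathrm N}(M,R)}{R^d}=\lim_{R\to\infty}\frac{\cN^{\mathrm D}(M,R)}{R^d}=\frac{|B_1|}{(2\pi)^d}\sqrt{\det M}
\end{equation}
for positive definite $M$.

We also need a Dirichlet version of Definition \ref{def:count}.
Let $N_U^0(\eps)$ be defined like $N_U(\eps)$, using only vectors $v$ such that $V_j\subset U$ whenever $v_j\ne0$.
Such vectors for disjoint open sets have disjoint supports, and they never jump across a common face.
Hence, for disjoint open sets $U_i\subset\Omega$,
\begin{equation}\label{eq:dirichlet}
N_\Omega(\eps)\ge\sum_iN^0_{U_i}(\eps).
\end{equation}

We first count eigenvalues on a fixed cube when the potential is close to a quadratic.

\begin{lemma}[Local count]\label{lem:local}
Let $Q=Q_R$, and let $f_m$ be polyhedral functions converging locally uniformly on $\R^d$ to $\frac12z^\top Mz$, where $M\succeq0$.
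Let $w_m$ be continuous weights on $\overline Q$ between two fixed positive constants, with $\int_Q|w_m-1|\,(dz+d\Delta f_m)\to0$.
Then, for every $\eta>0$,
$$
\limsup_mN_Q(1;f_m,w_m)\le\cN^{\mathrm N}(M+\eta I,R),\qquad
\liminf_mN_Q^0(1;f_m,w_m)\ge\cN^{\mathrm D}(M,R).
$$
\end{lemma}

\begin{proof}
The measures $D^2f_m$ are locally bounded and converge vaguely to $M\,dz$.
By the hypothesis on the weights, the same holds on $Q$ for $w_mD^2f_m$ and $w_m^{-1}D^2f_m$.

\textbf{Upper bound.}
Suppose $N_Q(1)\ge p$ along a subsequence.
Choose $v_m^1,\dots,v_m^p$ orthonormal in $L^2(Q,w_m\,dz)$ such that $\cE_Q^{w_m}(v)\le\int_Qv^2w_m\,dz$ on their span.

Divide $Q$ into cubes of side $t$, and let $\Pi_t$ be the finite-rank operator that averages over them.
On each small cube, $f_m$ is within $O(t^2)+o(1)$ of an affine function.
Lemma \ref{lem:poincare} gives $\limsup_m\norm{v_m^l-\Pi_tv_m^l}_{L^2(Q)}^2=O(t^2)$.
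Since $t$ can be arbitrarily small, a further subsequence satisfies $v_m^l\to v^l$ in $L^2(Q)$ for each $l$.
The limits are orthonormal in $L^2(Q)$.

Let $v=\sum_lc_lv^l$ and $v_m=\sum_lc_lv_m^l$, so that $\cE_Q^{w_m}(v_m)\le|c|^2=\norm v_{L^2(Q)}^2$.
For $\xi\in C_c^\infty(Q;\R^d)$, the divergence theorem on each cell, Cauchy--Schwarz, and (\ref{eq:hessian}) give
\begin{align*}
\Bigl|\int_Qv_m\dive\xi\,dz\Bigr|
&=\Bigl|\sum_{i<j}(v_{m,i}-v_{m,j})\int_{V_i\cap V_j}\frac{\xi\cdot(y_j-y_i)}{|y_j-y_i|}\,dS\Bigr|\\
&\le\cE_Q^{w_m}(v_m)^{1/2}\Bigl(\int_Qw_m^{-1}\,\xi^\top D^2f_m\,\xi\Bigr)^{1/2}.
\end{align*}
In the limit,
$$
\Bigl|\int_Qv\dive\xi\,dz\Bigr|\le\norm v_{L^2(Q)}\Bigl(\int_Q\xi^\top(M+\eta I)\xi\,dz\Bigr)^{1/2}.
$$
Thus $v\in H^1(Q)$ and $\int_Q\nabla v^\top(M+\eta I)^{-1}\nabla v\,dz\le\int_Qv^2dz$.
The min--max principle yields $p\le\cN^{\mathrm N}(M+\eta I,R)$.

\textbf{Lower bound.}
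We may assume that $M$ is positive definite.
For each compact set $K$,
\begin{equation}\label{eq:subdiff}
\sup\bigl\{|z-M^{-1}y|:y\in\partial f_m(z),\ z\in K\text{ or }M^{-1}y\in K\bigr\}\longrightarrow0 .
\end{equation}
For $z\in K$, this is the local uniform convergence of subdifferentials.
For $M^{-1}y\in K$, note that $z$ minimizes the convex function $z'\mapsto f_m(z')-y\cdot z'$.
On any fixed sphere centered at $M^{-1}y$, that function eventually exceeds its value at the center, uniformly in $y$.
Its minimizers therefore lie inside the sphere.

Choose a subspace $\mathcal W\subset C_c^\infty(Q)$ of dimension $\cN^{\mathrm D}(M,R)$ on which $\int g^2-\int\nabla g^\top M^{-1}\nabla g$ is positive definite.
For $g\in\mathcal W$, define $v_{m,j}\coloneqq g(M^{-1}y_j)$, where the $y_j$ are the slopes of $f_m$.
By (\ref{eq:subdiff}), the cells with $v_{m,j}\ne0$ lie in $Q$ for large $m$, and $v_m\to g$ uniformly.
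Moreover, uniformly over $z\in V_i\cap V_j\cap Q$,
$$
v_{m,j}-v_{m,i}=(M^{-1}\nabla g(z))\cdot(y_j-y_i)+o(|y_j-y_i|).
$$
Together with (\ref{eq:hessian}), this gives
$$
\cE_Q^{w_m}(v_m)=\int_Qw_m\,(M^{-1}\nabla g)^\top D^2f_m\,(M^{-1}\nabla g)+o(1)\longrightarrow\int_Q\nabla g^\top M^{-1}\nabla g\,dz .
$$
The quadratic forms $g\mapsto q_{Q,1}(v_m)$ on the finite-dimensional space $\mathcal W$ thus converge to a positive definite form.
They are positive definite for large $m$, which proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
It suffices to prove the convergence along a further subsequence of any given subsequence.
Write $r=r_m$.
Constants in this proof may depend on the bounds for $w_m$.

\textbf{Step 1.}
We rescale the potentials around almost every point.
For $x\in\Omega$, put
$$
u_{m,x}(z)\coloneqq r^{-2}\bigl(u_m(x+rz)-u_m(x)-r\nabla\varphi(x)\cdot z\bigr),\qquad
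w_{m,x}(z)\coloneqq\frac{w_m(x+rz)}{\rho(x)} .
$$
For an integer $J$ and a compact set $K\subset\Omega$, and for large $m$,
$$
\int_K\int_{B_J}r^{-1}|\nabla u_m-\nabla\varphi|(x+rz)\,dz\,dx\le|B_J|\,r^{-1}\norm{\nabla u_m-\nabla\varphi}_1\longrightarrow0 .
$$
Along a subsequence, the inner integral tends to zero for almost every $x$ and every $J$.
By (\ref{eq:alexandrov}), $\nabla u_{m,x}\to H(x)z$ in $L^1_{\mathrm{loc}}(\R^d)$.
The functions $u_{m,x}$ are convex and vanish at the origin, so they converge locally uniformly to $\frac12z^\top H(x)z$.

\textbf{Step 2.}
We show that, along a further subsequence, for almost every $x$ and every $J$,
\begin{equation}\label{eq:weights}
\int_{B_J}|w_{m,x}-1|\,(dz+d\Delta u_{m,x})\longrightarrow0 .
\end{equation}
Let $\chi_m$ be a standard mollifier supported in $B_{s_m}$, and put $h_m\coloneqq1+\chi_m*\Delta u_m$.
If $|x''-x'|\le s_m$, then $|w_m(x'')-\rho(x)|\le\omega_m(x')+|\rho(x')-\rho(x)|$.
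Average this inequality in $x'$ against $\chi_m(x'-x'')$ and integrate in $x''$.
For large $m$, the integral in (\ref{eq:weights}) is at most
$$
Cr^{-d}\int_{B(x,(J+1)r)}\bigl(\omega_m(x')+|\rho(x')-\rho(x)|\bigr)\,h_m(x')\,dx' .
$$
Write $\Delta\varphi=\tr H\,dx+\zeta$ with $\zeta$ singular, and put $h\coloneqq1+\tr H$.
Then $h_m=h+\chi_m*\zeta+g_m$, where
$$
g_m\coloneqq(\chi_m*h-h)+\dive\bigl(\chi_m*(\nabla u_m-\nabla\varphi)\bigr).
$$
Since $\norm{\nabla\chi_m}_{L^1}\le C/s_m$, we have $g_m\to0$ in $L^1_{\mathrm{loc}}(\Omega)$.
As $\omega_m$ and $\rho$ are bounded, the preceding integral is at most
$$
Cr^{-d}\int_{B(x,(J+1)r)}\bigl(\omega_mh+|g_m|+|\rho-\rho(x)|\,h\bigr)\,dx'+Cr^{-d}\zeta\bigl(B(x,(J+2)r)\bigr).
$$
The function $\omega_mh+|g_m|$ tends to zero in $L^1_{\mathrm{loc}}(\Omega)$.
So do its averages over balls, and they tend to zero almost everywhere along a subsequence.
The other two terms tend to zero almost everywhere by Lebesgue's differentiation theorem.
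This proves (\ref{eq:weights}).

\textbf{Step 3.}
We prove the lower bound.
Fix $R\ge1$, and put $Q^x\coloneqq x+rQ_R$.
Rescaling divides lengths and slope differences by $r$.
Thus, when $Q^x\subset\Omega$,
$$
N_{Q^x}(r^2;u_m,w_m)=N_{Q_R}(1;u_{m,x},w_{m,x}),
$$
and likewise for $N^0$.
By Steps 1 and 2, Lemma \ref{lem:local} applies with $M=H(x)$ for almost every $x$.

Apply (\ref{eq:dirichlet}) to the cubes $Q^x\subset\Omega$ with centers in a translate of the lattice $Rr\mathbb Z^d$, and average over the translate.
This gives
$$
r^dN_\Omega(r^2)\ge R^{-d}\int_{\{x:\,Q^x\subset\Omega\}}N^0_{Q^x}(r^2)\,dx .
$$
Use Fatou's lemma first as $m\to\infty$ and then as $R\to\infty$.
With (\ref{eq:classical}), we obtain the required lower bound.

\textbf{Step 4.}
We prove the upper bound.
Fix also $\eta>0$ and $T<\infty$.
Let $\Omega_T\coloneqq\{x\in\Omega:H(x)\preceq TI\}$, and define the set of good centers
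$$
\mathcal G_m\coloneqq\bigl\{x\in\Omega_T:Q^x\subset\Omega,\ N_{Q^x}(r^2)\le\cN^{\mathrm N}(H(x)+\eta I,R)\bigr\}.
$$
The counts are integers, so Lemma \ref{lem:local} shows that almost every $x\in\Omega_T$ eventually belongs to $\mathcal G_m$.
The set $\mathcal B_m\coloneqq(\Omega+rQ_R)\setminus\mathcal G_m$ of bad centers therefore satisfies $|\mathcal B_m|\to|\Omega\setminus\Omega_T|$.

Fix a translate of the lattice.
Let $k$ be the number of its points in $\mathcal B_m$, and let $E$ be the union of the corresponding sets $Q^x\cap\Omega$.
Then $|E+B_r|\le(3Rr)^dk$.
Apply Lemma \ref{lem:cover} to $u_m$ and $E$ with $\eps=r^2/(3\kappa')$, where $\kappa'$ bounds $\sup w_m/\inf w_m$.
Each set $E\cap P_i$ has diameter at most $3r$ and so meets at most $5^d$ cubes.
Each set $Q^x\cap\Omega\cap\operatorname{int}P_i$ with $x$ bad is convex and has count at most one, by (\ref{eq:onemode}).
Hence (\ref{eq:bracket}) gives
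$$
N_\Omega(r^2)\le\sum_{x\text{ good}}N_{Q^x}(r^2)+Cr^{-d}\bigl((Rr)^dk\bigr)^{1/2},
$$
where $C$ does not depend on $R$, $\eta$, or $T$.

The average of $(Rr)^dk$ over translates is $|\mathcal B_m|$.
Averaging and using Jensen's inequality, we find
$$
\limsup_mr^dN_\Omega(r^2)\le\int_{\Omega_T}R^{-d}\cN^{\mathrm N}(H(x)+\eta I,R)\,dx+C\,|\Omega\setminus\Omega_T|^{1/2}.
$$
The integrand is at most $R^{-d}\cN^{\mathrm N}((T+\eta)I,R)$, which is bounded in $R\ge1$.
Let $R\to\infty$ using (\ref{eq:classical}), then $\eta\to0$, and finally $T\to\infty$.
This gives the matching upper bound.
\end{proof}

\subsection{Trace formula and order of the bias}\label{app:trace}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
\textbf{Step 1.}
Fix $y_1,\dots,y_n\in\overline B_1$, and put $F(a)\coloneqq\cM(\mu,\sum_ja_j\delta_{y_j})$.
This function is Lipschitz on the closed simplex.
We claim that it is $C^2$ on the open simplex and satisfies
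\begin{equation}\label{eq:generator}
\cK\Bigl(\mu,\sum_ja_j\delta_{y_j}\Bigr)=-\sum_{i<j}a_ia_j\,\partial^2_{e_i-e_j}F(a).
\end{equation}

Suppose first that the points are distinct.
By Lemma \ref{lem:masses}, the map from $\psi$ to the cell masses has derivative $-\sL$.
By Theorem \ref{thm:eigen}, the kernel of $\sL$ consists of the constant vectors.
The inverse function theorem gives a local $C^1$ inverse $\psi(a)$, and duality gives
$$
F(a)=\int\max_j\bigl(x\cdot y_j-\psi_j(a)\bigr)\,d\mu+a\cdot\psi(a).
$$
The gradient of the integral with respect to $\psi$ is $-a$.
For directions $h$ with $\sum_jh_j=0$, it follows that $\partial_hF=h\cdot\psi(a)$ and $\partial_h^2F=-h^\top\sL^+h$, where $\sL^+$ is the pseudoinverse.

Let $D\coloneqq\diag(a)$, and choose eigenvectors $v^0=(1,\dots,1)^\top,v^1,\dots,v^{n-1}$ orthonormal for $D$.
Then
$$
\sum_{i<j}a_ia_j(e_i-e_j)(e_i-e_j)^\top=D-aa^\top=\sum_{l\ge1}(Dv^l)(Dv^l)^\top,
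$$
and $(Dv^l)^\top\sL^+Dv^l=1/\lambda_l$.
Taking the trace against $\sL^+$ proves (\ref{eq:generator}).

If some points coincide, $F$ depends only on the merged masses.
The terms with $y_i=y_j$ vanish, and the others combine into the same expression for the merged measure.
Thus (\ref{eq:generator}) holds in all cases, and every summand $-a_ia_j\partial^2_{e_i-e_j}F$ is nonnegative.

\textbf{Step 2.}
Take $y_j=Y_j$ and $a=A$, and put $b_n\coloneqq\E\,\cM(\mu,\widetilde\nu_n)$.
Fix $i<j$.
Conditionally on the target points, on $s=A_i+A_j$, and on the other weights, the ratio $t=A_i/s$ is uniform on $(0,1)$.
Let $g(t)$ be the value of $F$ as a function of this ratio.
Then $A_iA_j\partial^2_{e_i-e_j}F=t(1-t)g''(t)$.
Since $g$ is Lipschitz, two integrations by parts give
$$
-\int_0^1t(1-t)g''(t)\,dt=2\int_0^1g(t)\,dt-g(0)-g(1).
$$
The expectation of $\int_0^1g$ is $b_n$.

The values $g(0)$ and $g(1)$ correspond to $n-1$ independent points of law $\nu$ carrying Dirichlet$(2,1,\dots,1)$ weights.
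This weight distribution has density $(n-1)a_1$ with respect to the uniform one.
The points are exchangeable, so we may replace that density by its symmetrization $\sum_la_l=1$.
Hence $\E\,g(0)=\E\,g(1)=b_{n-1}$.

Summing over the $n(n-1)/2$ pairs gives $\E\,\cK(\mu,\widetilde\nu_n)=n(n-1)(b_n-b_{n-1})$.
The first formula now follows from (\ref{eq:biasgap}).
The second follows by summation, because $\beta_n\le2\,\E\,W_1(\mu_n,\mu)+2\,\E\,W_1(\nu_n,\nu)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
\textbf{Upper bound.}
By scaling, it suffices to prove $\beta_n\le C_d\kappa\,a_{n,d}$ under our normalization.
Suppose first that $\rho$ is continuous on $\overline\Omega$.
The measure $\widetilde\nu_m$ has at most $m$ atoms, so Theorem \ref{thm:eigen} gives
\begin{equation}\label{eq:Kbound}
\cK(\mu,\widetilde\nu_m)\le C_d\,\kappa\sum_{j<m}j^{-2/d}\le C_d\,\kappa\,m\,a_{m,d}\qquad(m\ge2).
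\end{equation}
Insert this in Theorem \ref{thm:trace} and use $\sum_{m>n}a_{m,d}/m\le C_d\,a_{n,d}$.

For measurable $\rho$, extend it by $\rho_-$ outside $\Omega$, mollify, restrict to $\Omega$, and normalize.
The resulting continuous densities have ratio at most $\kappa$ and converge to $\rho$ in $L^1(\Omega)$.
By (\ref{eq:biasgap}), $\beta_n$ is continuous in the source for $W_1$, so the bound passes to the limit.

\textbf{Lower bound.}
For $d=2$, this is part of Theorem \ref{thm:planar}, whose proof uses only the upper bound just established.
Let $d\ge3$.
There are $M<\infty$ and a set $E$ with $\mu(E)>0$ such that, for all $x\in E$, $z\in\R^d$, and $t>0$,
$$
\varphi(x+z)\le\varphi(x)+\nabla\varphi(x)\cdot z+M|z|^2,\qquad
\nu\bigl(B(\nabla\varphi(x),t)\bigr)\le Mt^d .
$$
Indeed, the first inequality holds with some $M$ at almost every $x$, by (\ref{eq:alexandrov}) and Lipschitz continuity.
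The second holds with some $M$ for Lebesgue almost every center, hence on a set of positive $\nu$-measure.

The first inequality implies $G_\varphi(x,y)\ge|y-\nabla\varphi(x)|^2/(4M)$.
By the second, with probability at least $1/2$ no $Y_j$ lies in $B(\nabla\varphi(x),(2Mn)^{-1/d})$.
Since $\nabla u_n(x)$ is one of the $Y_j$, formula (\ref{eq:biasgap}) gives $\beta_n\ge\mu(E)(2Mn)^{-2/d}/(4M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:batch}]
An empirical measure of size $m$ is the average of the empirical measures of its $n$-point subsamples.
Also $\mu=\E\,\mu_n$ and $\nu=\E\,\nu_n$.
Joint convexity of $W_2^2$ therefore places each of the four biases in $[0,\beta_n]$.
The measure $\overline\pi_n$ couples $\mu$ and $\nu$, and $\int G_\varphi\,d\overline\pi_n=\beta_n/2$.
Theorem \ref{thm:order} and Lemma \ref{lem:gap} give the conclusions.
\end{proof}

\subsection{The planar limit}\label{app:planar}

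\begin{proof}[Proof of Lemma \ref{lem:source}]
Set
$$
\mathcal R\coloneqq\int f\,d(\mu'-\mu)+\cM(\mu,\sigma)-\cM(\mu',\sigma)=\int G_f(x,\nabla f'(x))\,d\mu'\ge0 .
$$
Duality gives $\cM(\mu,\sigma)-\cM(\mu',\sigma)\le\int f'\,d(\mu-\mu')$.
Hence
$$
\mathcal R\le\int(f-f')\,d(\mu'-\mu)\le\delta\,\norm{\nabla f-\nabla f'}_1 .
$$
On the other hand, Lemma \ref{lem:gap} gives $\norm{\nabla f-\nabla f'}_1\le C\mathcal R^{1/2}$.
These two inequalities imply both assertions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Extend $\rho$ by $\rho_-$ outside $\Omega$, and put
$$
\theta_s(x)\coloneqq s^{-d}\int_{B(x,3\sqrt d\,s)}|\rho(x')-\rho(x)|\,dx',\qquad
\eta_n\coloneqq\frac1n+\sup_{0<s\le t_n\log n}\int_\Omega\theta_s\,dx .
$$
Lebesgue's differentiation theorem and bounded convergence give $\eta_n\to0$.
Take $s=s_n\coloneqq t_n\min\{\log n,\eta_n^{-1/(4d)}\}$.

Tile $\R^d$ by cubes of side $s$, and write $g_Q$ for the mean of a function $g$ on a cube $Q$.
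Call $Q$ good if $Q\subset\Omega$ and $\int_Q|\rho-\rho_Q|\le2\eta_n^{1/2}|Q|$.
Let $\widetilde\rho_n$ equal $\rho_Q$ on each good cube and $\rho$ elsewhere.
Its restriction to $\Omega$ is a probability density.
On a good cube, the Sobolev--Poincar\'e inequality and boundedness of $\rho$ give
$$
\Bigl|\int_Qg\,(\rho-\rho_Q)\,dx\Bigr|
\le\norm{g-g_Q}_{L^{d/(d-1)}(Q)}\norm{\rho-\rho_Q}_{L^d(Q)}
\le Cs\,\eta_n^{1/(2d)}\int_Q|\nabla g|\,dx .
$$
Summing over cubes yields $\delta(\mu,\widetilde\rho_n\,dx)\le Ct_n\eta_n^{1/(4d)}=o(t_n)$.

Suppose $\theta_s(x)\le\eta_n^{1/2}$ and $B(x,3\sqrt d\,s)\subset\Omega$.
Every cube $Q$ meeting $\overline B(x,2s)$ then satisfies $\int_Q|\rho-\rho(x)|\le\eta_n^{1/2}|Q|$.
Such a cube is good, and $|\rho_Q-\rho(x)|\le\eta_n^{1/2}$.
Thus $|\widetilde\rho_n-\rho(x)|\le\eta_n^{1/2}$ on $B(x,2s)$.
By Markov's inequality, these points $x$ fill $\Omega$ up to a set of measure $o(1)$.

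Finally, mollify $\widetilde\rho_n$ at a scale below $s$, restrict to $\Omega$, and normalize to obtain $\rho_n$.
Choose the scale so small that $\norm{\rho_n-\widetilde\rho_n}_{L^d(\Omega)}\le t_n^2$ and the normalizing factor is within $1/(2n)$ of one.
The Sobolev--Poincar\'e inequality on $\Omega$ shows that this changes $\delta$ by $O(t_n^2)$.
All the stated properties follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Let $\mu^{(n)}$, $\rho_n$, and $s_n$ be given by Lemma \ref{lem:approx}, and put $\delta_n\coloneqq\delta(\mu,\mu^{(n)})=o(t_n)$.
Write $u_m^{(n)}$ for the potential from $\mu^{(n)}$ to $\widetilde\nu_m$.

\textbf{Step 1.}
We replace the source.
The upper bound of Theorem \ref{thm:order} and (\ref{eq:maperror}) give $\E\,\norm{\nabla u_m-\nabla\varphi}_1\le Ct_n$ for $m\ge n\ge3$.
Apply Lemma \ref{lem:source} to the targets $\nu$ and $\widetilde\nu_n$, and use (\ref{eq:biasgap}) for both sources.
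We obtain
\begin{equation}\label{eq:replace}
|\beta_n(\mu^{(n)},\nu)-\beta_n(\mu,\nu)|\le2\delta_n\,\E\,\norm{\nabla u_n-\nabla\varphi}_1+C\delta_n^2=o(t_n^2).
\end{equation}
The same lemma gives
\begin{equation}\label{eq:uniformmap}
\E\,\norm{\nabla u_m^{(n)}-\nabla\varphi}_1\le C(t_n+\delta_n)=o(s_n),\qquad\text{uniformly in }m\ge n .
\end{equation}

\textbf{Step 2.}
We evaluate the trace.
Fix an integer $J\ge2$ and any sequence $m=m(n)\in[n,Jn]$.
Abbreviate $N_n(\eps)\coloneqq N_\Omega(\eps;u_m^{(n)},\rho_n)$.
In (\ref{eq:K}), the range $\eps\le1/n$ contributes at most $m/n\le J$.
The range $\eps\ge1$ contributes at most $C$, by Theorem \ref{thm:eigen}.
Substituting $\eps=n^{-\tau}$ in the remaining range gives
$$
\frac{\E\,\cK(\mu^{(n)},\widetilde\nu_m)}{\log n}=\int_0^1\E\bigl[n^{-\tau}\bigl(N_n(n^{-\tau})-1\bigr)\bigr]\,d\tau+o(1).
$$
The random variable in brackets is bounded by a constant, again by Theorem \ref{thm:eigen}.

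Fix $\tau\in(0,1)$, and put $r_n\coloneqq n^{-\tau/2}$, so that $s_n\le r_n$ for large $n$.
Realize the measures $\widetilde\nu_m$ on one probability space.
By (\ref{eq:uniformmap}), every subsequence has a further subsequence along which $\norm{\nabla u_m^{(n)}-\nabla\varphi}_1=o(s_n)$ almost surely.
Along it, Theorem \ref{thm:weyl} applies with the weights $\rho_n$.
Since $|B_1|/(2\pi)^2=1/(4\pi)$, we conclude that $n^{-\tau}N_n(n^{-\tau})\to\cA/(4\pi)$ in probability.
The sequence $m(n)$ was arbitrary, so bounded convergence yields
\begin{equation}\label{eq:tracelimit}
\sup_{n\le m\le Jn}\Bigl|\frac{\E\,\cK(\mu^{(n)},\widetilde\nu_m)}{\log n}-\frac{\cA}{4\pi}\Bigr|\longrightarrow0 .
\end{equation}

\textbf{Step 3.}
We sum the trace formula for the source $\mu^{(n)}$.
We have
$$
\sum_{n<m\le Jn}\frac1{m(m-1)}=\frac1n\Bigl(1-\frac1J\Bigr).
$$
By (\ref{eq:Kbound}), the terms with $m>Jn$ contribute at most $C\log(Jn)/(Jn)$.
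Theorem \ref{thm:trace} and (\ref{eq:tracelimit}) therefore give
$$
\limsup_{n\to\infty}\Bigl|\frac n{\log n}\,\beta_n(\mu^{(n)},\nu)-\frac{\cA}{2\pi}\Bigr|\le\frac CJ .
$$
Letting $J\to\infty$ and using (\ref{eq:replace}) proves the limit.
Its finiteness and the characterization of the case $\cA=0$ follow from Lemma \ref{lem:jacobian}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Ajtai et~al.(1984)]{AKT}
Ajtai, M., Koml\'os, J., and Tusn\'ady, G. (1984). On optimal matchings. \emph{Combinatorica} 4, 259--264.

\bibitem[Ambrosio et~al.(2008)]{AGS}
Ambrosio, L., Gigli, N., and Savar\'e, G. (2008). \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed. Birkh\"auser.

\bibitem[Ambrosio et~al.(2022)]{AGT}
Ambrosio, L., Goldman, M., and Trevisan, D. (2022). On the quadratic random matching problem in two-dimensional domains. \emph{Electron. J. Probab.} 27.

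\bibitem[Ambrosio et~al.(2019)]{AST}
Ambrosio, L., Stra, F., and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173, 433--477.

\bibitem[Armegioiu et~al.(2026)]{AGGT}
Armegioiu, V., Goldman, M., Grotto, F., and Trevisan, D. (2026). Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.

\bibitem[Arya et~al.(2012)]{AFM}
Arya, S., da Fonseca, G.~D., and Mount, D.~M. (2012). Polytope approximation and the Mahler volume. \emph{Proc. ACM--SIAM Symposium on Discrete Algorithms}, 29--42.

\bibitem[Bansil and Kitagawa(2022)]{BK}
Bansil, M. and Kitagawa, J. (2022). Quantitative stability in the geometry of semi-discrete optimal transport. \emph{Int. Math. Res. Not.}; arXiv:2002.02022.

\bibitem[Bo\"it\'e et~al.(2026)]{BDN}
Bo\"it\'e, S., Delon, J., and Nadjahi, K. (2026). Expected batch optimal transport plans and consequences for flow matching. arXiv:2605.12174.

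\bibitem[Brascamp and Lieb(1976)]{BL}
Brascamp, H.~J. and Lieb, E.~H. (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 366--389.

\bibitem[Caffarelli(1992)]{Caffarelli}
Caffarelli, L.~A. (1992). The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.} 5, 99--104.

\bibitem[Caracciolo et~al.(2014)]{CLPS}
Caracciolo, S., Lucibello, C., Parisi, G., and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90, 012118.

\bibitem[Chizat et~al.(2020)]{Chizat}
Chizat, L., Roussillon, P., L\'eger, F., Vialard, F.-X., and Peyr\'e, G. (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. \emph{Advances in Neural Information Processing Systems} 33.

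\bibitem[Delalande and M\'erigot(2023)]{DM}
Delalande, A. and M\'erigot, Q. (2023). Quantitative stability of optimal transport maps under variations of the target measure. \emph{Duke Math. J.} 172, 3321--3357.

\bibitem[Dudley(1974)]{Dudley}
Dudley, R.~M. (1974). Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory} 10, 227--236.

\bibitem[Ethier and Griffiths(1993)]{EG}
Ethier, S.~N. and Griffiths, R.~C. (1993). The transition function of a Fleming--Viot process. \emph{Ann. Probab.} 21, 1571--1590.

\bibitem[Evans and Gariepy(2015)]{EvansGariepy}
Evans, L.~C. and Gariepy, R.~F. (2015). \emph{Measure Theory and Fine Properties of Functions}, revised ed. CRC Press.

\bibitem[Feng(2026)]{Feng}
Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.

\bibitem[Jeon(2026)]{Jeon}
Jeon, J. (2026). Sharp error asymptotics for expected batch optimal transport plans: the semidiscrete case. arXiv:2612.01230.

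\bibitem[Kitagawa et~al.(2019)]{KMT}
Kitagawa, J., M\'erigot, Q., and Thibert, B. (2019). Convergence of a Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.} 21, 2603--2651.

\bibitem[Li and Nochetto(2021)]{LN}
Li, W. and Nochetto, R.~H. (2021). Quantitative stability and error estimates for optimal transport plans. \emph{IMA J. Numer. Anal.} 41, 1941--1965.

\bibitem[Manole et~al.(2024)]{MBNW}
Manole, T., Balakrishnan, S., Niles-Weed, J., and Wasserman, L. (2024). Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.} 52, 966--998.

\bibitem[Manole and Niles-Weed(2024)]{MNW}
Manole, T. and Niles-Weed, J. (2024). Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.} 34, 1108--1135.

\bibitem[McCann(1997)]{McCann}
McCann, R.~J. (1997). A convexity principle for interacting gases. \emph{Adv. Math.} 128, 153--179.

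\bibitem[Netrusov and Safarov(2005)]{NS}
Netrusov, Y. and Safarov, Y. (2005). Weyl asymptotic formula for the Laplacian on domains with rough boundaries. \emph{Comm. Math. Phys.} 253, 481--509.

\bibitem[Pr\'ekopa(1973)]{Prekopa}
Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 335--343.

\bibitem[Sch\"utt(1994)]{Schutt}
Sch\"utt, C. (1994). Random polytopes and affine surface area. \emph{Math. Nachr.} 170, 227--249.

\bibitem[Villani(2003)]{Villani}
Villani, C. (2003). \emph{Topics in Optimal Transportation}. American Mathematical Society.

\bibitem[Xu(2026)]{Xu}
Xu, Y. (2026). Random matching between distinct distributions in two dimensions. arXiv:2610.40509.

\end{thebibliography}

\end{document}
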